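# Short local algebras beyond the Koszul range (and the sharpness of the Golod–Shafarevich theorem)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ringel and Zhang showed that a short local algebra of Hilbert type $(e,a)$ can have non-projective Koszul modules only if $a\le\frac14e^2$, and they found the least possible growth of the Betti numbers in this range. We treat the remaining range. For every $a>\frac14e^2$ and every field, we construct an algebra over which the linear parts of all minimal resolutions have bounded length. Equivalently, there is a finite-dimensional quadratic algebra with $e$ generators and $\lfloor\frac14e^2\rfloor+1$ relations, so that the Golod–Shafarevich bound is sharp. We also prove a lower bound for the growth of the Betti numbers which is stronger than the one suggested by Ringel and Zhang. Over an infinite field, this bound is attained for all but $O(e^{4/3})$ values of $a$, and it is asymptotically optimal for all values.

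2020 Mathematics Subject Classification: Primary 16G10; Secondary 16E05, 16S37, 16P90.

## 1. Introduction.

Let $k$ be a field. A *short local algebra* is a finite-dimensional $k$-algebra $A$ with radical $J$ such that $A/J=k$ and $J^3=0$. Its *Hilbert type* is $(e,a)=(\dim J/J^2,\dim J^2)$. We assume $e\ge1$ and note that $0\le a\le e^2$. Modules are left modules of finite length, and $S$ is the simple module. As in [RZ], we write $|M|$ for the length of $M$ and
$$t(M)=|\operatorname{top}M|,\qquad t_n(M)=t(\Omega^nM),\qquad \gamma(M)=\limsup_n\sqrt[n]{t_n(M)},\qquad \gamma_A=\gamma(S).$$

**1.1. The Koszul range.** By Theorems 2, 5 and 7 of [RZ], there is an algebra of Hilbert type $(e,a)$ with a non-projective Koszul module if and only if $a\le\frac14e^2$. In this range the minimum of $\gamma_A$ is $\frac12(e+\sqrt{e^2-4a}\,)$, the spectral radius of $\omega^e_a=\left[\begin{smallmatrix}e&-1\\a&0\end{smallmatrix}\right]$.

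For $a>\frac14e^2$, every non-projective module $M$ satisfies $\gamma(M)=\gamma_A$ by [RZ, 5.5]. The spectral radius is now $\sqrt a$, and it is suggested in [RZ, 1.6] that it is still a lower bound for $\gamma_A$.

**1.2. The opposite of the Koszul property.** Let $M$ have Loewy length at most 2, and put $w(M)=a\,t(M)-|J\Omega M|$. There is a decomposition
$$\Omega M\simeq\Lambda M\oplus S^{w(M)}$$
(see [RZ, 3.1], or 2.1 below). We call $\Lambda M$ the *linear part* of $\Omega M$. By [RZ, 3.3, 4.1], $M$ is Koszul if and only if $\Lambda^nM\simeq\Omega^nM$ for all $n$. Our main result says that the opposite extreme occurs as soon as Koszul modules are excluded.

A *quadratic algebra of type $(e,a)$* is an algebra $T(V)/(R)$, where $\dim V=e$ and $R\subseteq V\otimes V$ is a subspace of dimension $a$.

**Theorem 1.** *Let $k$ be any field, $e\ge1$ and $0\le a\le e^2$. The following conditions are equivalent.*

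(i) $a>\frac14e^2$.

(ii) *There is a finite-dimensional quadratic algebra of type $(e,a)$.*

(iii) *There are a short local algebra of Hilbert type $(e,a)$ and a number $n$ such that $\Lambda^nM=0$ for all modules $M$ of Loewy length at most 2.*

*Over an algebra as in* (iii), *the module $\Omega^{n+1}M$ is a direct sum of copies of $S,\Omega S,\dots,\Omega^{n-1}S$, for every module $M$.*

That (ii) implies (i) is the Golod–Shafarevich theorem [GS]. The converse is stated as a conjecture at the end of [IS3]; the question, including its dependence on the field, is also raised in [E, 2.1]. Wisliceny [W] constructed finite-dimensional algebras with about $\frac14e^2+\frac12e$ relations. The best earlier result known to us is due to Iyudu and Shkarin [IS2]. They obtain (ii) for $a>\frac14(e^2+e)$, and they show that relations of the form $uv=0$ and $uv=u'v'$ in the generators cannot do better.

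**1.3. A lower bound for $\gamma_A$.** Let $\frac14e^2<a\le e^2$. Define $b_n=b_n(e,a)$ by
$$b_{-1}=0,\qquad b_0=1,\qquad b_{n+1}=eb_n-ab_{n-1}.$$
Let $N\ge 1$ be such that $b_0,\dots,b_N>0\ge b_{N+1}$, and put $G(z)=\sum_{n=0}^Nb_nz^n$. Let $g(e,a)$ be the unique positive root of
$$X^{N+1}+b_{N+1}X-ab_N .$$

**Theorem 2.** *Let $A$ be a short local algebra of Hilbert type $(e,a)$ with $a>\frac14e^2$. Then*
$$\gamma_A\ \ge\ g(e,a)\ \ge\ a^{\frac12+\frac1{2N+2}}.$$
*We have $\gamma_A=g(e,a)$ if and only if $\sum_nt(\Lambda^nS)z^n=G(z)$.*

Together with [RZ, Theorem 7], this shows that the spectral radius of $\omega^e_a$ is a lower bound for $\gamma_A$ for every Hilbert type. For $a>\frac14e^2$ and $e\ge2$, that bound is never attained. For example, $g(3,3)=27^{1/5}>\sqrt3$ and $g(e,e^2)=e^{3/2}$.

**1.4. Optimality.** For $n\ge2$, let $\varphi_n=\frac14\cos^{-2}\frac{\pi}{n+1}$. These numbers decrease from $\varphi_2=1$, $\varphi_3=\frac12$ to the limit $\frac14$.

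**Theorem 3.** *Let $k$ be infinite and $\frac14e^2<a\le e^2$. The numbers $\gamma_A$, with $A$ of Hilbert type $(e,a)$, have a minimum $\gamma(e,a)$.*

(a) *If $|a-\varphi_ne^2|\ge e$ for all $n\ge2$, then there is a quadratic algebra of type $(e,a)$ with Hilbert series $G(z)$, and $\gamma(e,a)=g(e,a)$. For given $e$, this hypothesis excludes only $O(e^{4/3})$ values of $a$.*

(b) *As $e\to\infty$, we have $\gamma(e,a)/g(e,a)\to1$, uniformly in $a$.*

Anick [A2] conjectured that $G(z)$ is always the Hilbert series of a quadratic algebra of type $(e,a)$, and he proved this for $a\ge\frac12e^2$. Iyudu and Shkarin extended the range to $a\ge\frac49(e^2+e)$ and settled further special cases [IS1]. In [IS3] they proved an asymptotic version which concerns the degree of nilpotency. Part (a) proves the conjecture for a proportion of the values of $a$ which tends to 1.

We do not prove $\gamma(e,a)=g(e,a)$ for the excluded values. By Theorem 2 and 2.2, this equality is equivalent to Anick's conjecture for $(e,a)$.

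**1.5. Outline of the paper.** Section 2 relates the operator $\Lambda$ to quadratic algebras. Theorem 1 is proved in section 3, Theorem 2 in section 4, and Theorem 3 in section 5.

## 2. The linear part of the syzygy modules.

**2.1.** Let $A$ be a short local algebra of Hilbert type $(e,a)$. Choose a complement of $J^2$ in $J$ and write it as the dual $V^*$ of a vector space $V$. The multiplication $V^*\otimes V^*\to J^2$ is surjective. Its kernel is $R^\perp$ for a subspace $R\subseteq V\otimes V$ of dimension $a$, and every such subspace arises in this way. Put
$$B=T(V)/(R),\qquad h_n=\dim B_n,\qquad H(z)=\sum_nh_nz^n .$$

Let $J^2M=0$, and let $M^{(0)}$ be a complement of $JM$ in $M$. The kernel of the projective cover $A\otimes M^{(0)}\to M$ is
$$\Omega M=M^{(1)}\oplus(J^2\otimes M^{(0)}),\qquad\text{where}\quad M^{(1)}=\operatorname{Ker}(V^*\otimes M^{(0)}\to JM).$$
Let $\Lambda M=M^{(1)}\oplus J\Omega M$ be the submodule generated by $M^{(1)}$. A complement of $J\Omega M$ in $J^2\otimes M^{(0)}$ is a semisimple submodule of length $w(M)$. This gives the decomposition in 1.2, and the Krull–Schmidt theorem shows that $\Lambda M$ is unique up to isomorphism. By induction,
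$$\Omega^nM\simeq\Lambda^nM\oplus\bigoplus_{j=0}^{n-1}(\Omega^{n-1-j}S)^{w(\Lambda^jM)}.\tag{1}$$

**2.2. Lemma.** *We have $t(\Lambda^nM)\le h_nt(M)$ and $t(\Lambda^nS)=h_n$.*

Proof. Iterating 2.1, we identify the top of $\Lambda^nM$ with a subspace $M^{(n)}$ of $(V^*)^{\otimes n}\otimes M^{(0)}$. For $n\ge1$,
$$M^{(n+1)}=(V^*\otimes M^{(n)})\cap(R^\perp\otimes M^{(n-1)}).$$
The dual of $B_n$ is the intersection of the subspaces $(V^*)^{\otimes i}\otimes R^\perp\otimes(V^*)^{\otimes(n-2-i)}$. Thus $M^{(n)}\subseteq B_n^*\otimes M^{(0)}$. Equality holds for $M=S$, since $S^{(1)}=V^*$. $\square$

**2.3.** We have $|J\Lambda^nS|=eh_n-h_{n+1}$. Hence the numbers $w_n=w(\Lambda^nS)$ satisfy
$$w_n=ah_n-eh_{n+1}+h_{n+2},\qquad 0\le w_n\le ah_n .$$
Put $q(z)=1-ez+az^2$, $U(z)=\sum_nw_nz^{n+1}$ and $P(z)=\sum_nt_n(S)z^n$. The formula for $w_n$ and the decomposition (1) give
$$qH=1+zU,\qquad P=H+UP.\tag{2}$$
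The first identity is the Golod–Shafarevich inequality. The two together are Löfwall's formula [L] for the Poincaré series.

The coefficients of $H$ and $U$ are non-negative, and $P=H\sum_iU^i$. Therefore, for real $z>0$,
$$P(z)<\infty\iff H(z)<\infty\text{ and }U(z)<1\iff H(z)<\infty\text{ and }q(z)H(z)<1+z.\tag{3}$$
Recall that $1/\gamma_A$ is the radius of convergence of $P$.

## 3. Finite-dimensional quadratic algebras.

We pass from type $(e,a)$ to type $(e+2,a+e+1)$; this leaves $4a-e^2$ unchanged. Relations of the form $xv=vy$ already occur in the extension construction of [IS2]. That construction adds four generators and raises $4a-e^2$ by 4. To avoid this loss, we carry two linear forms on the relations through the induction.

**3.1. Obstructed pairs.** Let $B=T(V)/(R)$ be finite-dimensional, and let $\lambda,\lambda'\in R^*$. Let $I\subseteq T(V)$ be spanned by the elements
$$f\,(r-\lambda(r))\,f'\quad(\deg f\text{ even}),\qquad f\,(r-\lambda'(r))\,f'\quad(\deg f\text{ odd}),\tag{4}$$
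where $r\in R$ and $f,f'$ are homogeneous.

Then $W=T(V)/I$ is a right $T(V)$-module, and it is the direct sum of its even part $W_0$ and its odd part $W_1$. The elements of $V$ map each part to the other. An element $r\in R$ acts on $W_0$ as the scalar $\lambda(r)$ and on $W_1$ as the scalar $\lambda'(r)$.

If $B_n=0$, then every tensor of degree at least $n$ is congruent modulo $I$ to one of smaller degree. Thus *$W$ is finite-dimensional.* We call $(\lambda,\lambda')$ an *obstructed pair* for $B$ if $\lambda'\ne0$ and $W=0$.

**3.2. Proposition.** *Let $k$ be finite. Let $B=T(V)/(R)$ be finite-dimensional of type $(e,a)$, with an obstructed pair $(\lambda,\lambda')$. Let $E$ be generated by $V$ and two new elements $x,y$, with the relations*
$$xy=0,\qquad xv=vy\quad(v\in V),\qquad r=\lambda(r)x^2+\lambda'(r)y^2\quad(r\in R).$$
*Then $E$ is a finite-dimensional quadratic algebra of type $(e+2,a+e+1)$.*

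Proof. The type is clear. For $r=\sum_iv_i\otimes v_i'\in R$ and $c\in E$, write $r[c]=\sum_iv_icv_i'$. From $x^jv=vy^j$ and $xy=0$ we get
$$x\,r[1]=\lambda(r)x^3,\qquad r[x^j]=r[1]\,y^j=\lambda'(r)y^{j+2}\quad(j\ge1).\tag{5}$$

*Step 1: $x$ is nilpotent.* Since $1\in I$, we can write $1$ as a linear combination of elements (4) of even degree. Let $2s_0$ bound these degrees.

Assume that $x$ is not nilpotent. Let $m$ be large, and choose a linear form $\phi$ on $E$ with $\phi(x^{3m})=1$. We regard $x^{3m}$ as a product of $m$ blocks $x^3$. For a subset $C=\{c_1<\dots<c_s\}$ of $\{1,\dots,m\}$, define a linear form $\psi_C$ on $V^{\otimes2s}$ as follows. Given $v_1\otimes\dots\otimes v_{2s}$, replace the $c_l$-th block by $xv_{2l-1}v_{2l}$ for each $l$, and apply $\phi$. In particular, $\psi_\emptyset(1)=1$.

Let $r\in R$, and let $f,f'$ be homogeneous with $\deg f+\deg f'=2s-2$. We claim that
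$$\psi_C(f\,r\,f')=\begin{cases}\lambda(r)\,\psi_{C\setminus\{c_l\}}(ff')&\text{if }\deg f=2l-2,\\ \lambda'(r)\,\psi_{C\setminus\{c_l\}}(ff')&\text{if }\deg f=2l-1.\end{cases}\tag{6}$$
In the first case, the $c_l$-th block becomes $x\,r[1]=\lambda(r)x^3$.

In the second case, put $d=c_{l+1}-c_l$. Let $v$ be the last letter of $f$ and $v'$ the first letter of $f'$. By (5), the blocks numbered $c_l,\dots,c_{l+1}$ have the product
$$xv\,r[x^{3d-2}]\,v'=\lambda'(r)\,xv\,y^{3d}\,v'=\lambda'(r)\,x^{3d}\cdot xvv'.$$
This proves (6).

Since $k$ is finite, there are only finitely many linear forms on each $V^{\otimes2s}$. We apply Ramsey's theorem [R], using these forms as colours. If $m$ is large enough, there is a subset $Q\subseteq\{1,\dots,m\}$ with $s_0$ elements such that, for $C\subseteq Q$, the form $\psi_C$ depends only on the cardinality of $C$.

These forms define a linear form $\psi$ on $\bigoplus_{s\le s_0}V^{\otimes2s}$ with $\psi(1)=1$. By (6), $\psi$ vanishes on all elements (4) of even degree at most $2s_0$. This contradicts the choice of $s_0$.

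*Step 2: $y$ is nilpotent.* This follows from Step 1, the second formula in (5), and $\lambda'\ne0$.

*Step 3: $E$ is finite-dimensional.* Using $vy=xv$ and $xy=0$, we can rewrite any word as zero or as a word
$$y^ix^{j_0}v_1x^{j_1}\cdots v_sx^{j_s}\tag{7}$$
with the same number $s$ of letters from $V$.

Let $B_n=0$ and $s\ge n$. Then $v_1\otimes\dots\otimes v_s$ lies in the ideal $(R)$. Each $r[x^j]$ with $j\ge0$ lies in the subalgebra generated by $x$ and $y$. Hence (7) is a linear combination of words with $s-2$ letters from $V$.

Thus $E$ is spanned by the words (7) with $s<n$. By Steps 1 and 2, the exponents in the non-zero words are bounded. $\square$

**3.3. Lemma.** *Let $E$ be a finite-dimensional quadratic algebra generated by $V\oplus kx\oplus ky$, where $V=0$ is allowed. Assume that its space of relations is spanned by $xy$, the elements $xv-vy$ with $v\in V$, and a non-zero subspace $R_1$ of $(V\otimes V)+kx^2+ky^2$. Then $E$ has an obstructed pair.*

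Proof. Choose linear forms $\kappa,\kappa'$ on the space of relations as follows. Both take the value 1 on $xy$ and vanish on the elements $xv-vy$. On $R_1$, let $\kappa=0$ and $\kappa'\ne0$.

Consider the corresponding module $W$. It is finite-dimensional and $xy$ acts as the identity. Hence $x$ acts invertibly and $y=x^{-1}$ on $W$. From $xv=vx^{-1}$ we get $x^{-1}v=vx$. So $x$ commutes on $W$ with all products $vv'$, and therefore with $R_1$.

An element $r\in R_1$ with $\kappa'(r)=1$ acts as the projection onto $W_1$. This projection commutes with the invertible operator $x$, which interchanges $W_0$ and $W_1$. Hence $W=0$. $\square$

**3.4. Lemma.** *There are finite-dimensional quadratic algebras with an obstructed pair of the following types:* $(2,2)$ *over any field,* $(1,1)$ *if* $\operatorname{char}k\ne2$, *and* $(3,3)$ *if* $\operatorname{char}k=2$.

Proof. *Type $(2,2)$.* Take $k\langle x,y\rangle/(xy,\,x^2-y^2)$. Here $x^3=xy^2=0$ and $y^3=x^2y=0$. It follows that $yx^2=y^3=0$ and $y^2x=x^3=0$, so the algebra vanishes in degree 3. Now apply 3.3.

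*Type $(1,1)$.* Take $k[v]/(v^2)$ with $\lambda(v^2)=1$ and $\lambda'(v^2)=-1$. In $W$ we have $v=v^3=-v$. Thus $v=0$ and $1=v^2=0$.

*Type $(3,3)$ in characteristic 2.* Take generators $v,x,y$ with the relations
$$xy=0,\qquad xv=vy,\qquad v^2=x^2+y^2+vx .$$
For $j\ge1$ we have $vx^jv=v^2y^j=y^{j+2}$. We compute $v^3$ in two ways:
$$v\cdot v^2=x^2v+x^3+y^2x,\qquad v^2\cdot v=x^2v+y^2v+y^3 .$$
Hence $x^3+y^2x=y^2v+y^3$. Left multiplication by $x$ gives $x^4=0$, and then $y^6=vx^4v=0$. As in Step 3 of 3.2, the algebra is spanned by the words (7) with $s\le1$. So it is finite-dimensional.

Let $\kappa,\kappa'$ take the value 1 on $xy$ and the value 0 on $xv-vy$. On $r=v^2+x^2+y^2+vx$, let $\kappa(r)=0$ and $\kappa'(r)=1$. As in 3.3, we have $y=x^{-1}$ and $x^{-1}v=vx$ on $W$. Also, $r$ acts as the projection onto $W_1$, and $x^{-1}rx$ acts as the projection onto $W_0$. Therefore
$$1=r+x^{-1}rx=vx(1+x^2)\qquad\text{on }W.$$
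Thus $v$ is invertible on $W$ and commutes with $x$. Now $xv=vx^{-1}$ gives $x^2=1$. Hence $1=0$ on $W$, that is, $W=0$. $\square$

**3.5. Proof of Theorem 1.** *(i) implies (ii).* We may add relations, so it suffices to treat $a=\lfloor\frac14e^2\rfloor+1$. For $e=1$, take $k[v]/(v^2)$.

First let $k=\mathbb F_p$. Start with the algebras of 3.4, and apply 3.2 and 3.3 alternately. Since
$$\lfloor\tfrac14(e+2)^2\rfloor=\lfloor\tfrac14e^2\rfloor+e+1,$$
we obtain the required algebra for every $e$. Extension of scalars settles all fields of positive characteristic.

For characteristic zero, lift the relations of an example over $\mathbb F_p$ to relations with integer coefficients. The linear independence of the relations and the vanishing of $B_n$ both say that certain integer matrices have full rank. This holds modulo $p$, hence over $\mathbb Q$.

*(ii) implies (i).* If $H$ is a polynomial, then (2) gives $q(2/e)>0$. This means $a>\frac14e^2$.

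The equivalence of (ii) and (iii) follows from 2.2. For the last assertion, apply (1) to $\Omega M$, which has Loewy length at most 2. $\square$

**3.6. Remark.** If $k$ has at least four elements, there is a variant of 3.2 with an explicit bound. Let $B_n=0$, choose $0\ne\lambda\in R^*$ and $\beta\in k\setminus\{0,1,-1\}$, and use the relations
$$xy=\beta x^2,\qquad xv=vy,\qquad r=\lambda(r)y^2 .$$
Put $u=y-\beta x$. Then $xu=0$ and $r[y^ix^j]=\lambda(r)x^iy^{j+2}$, so that
$$x\,r[ux^j]=\lambda(r)\beta^{j+2}(1-\beta^2)\,x^{j+4}\qquad(j\ge0).$$
For $j=1$ this gives $x\,r[ux]\,u=0$. Thus the elements $xvu$ satisfy the relations $R$, and $(xVu)^n=0$.

The same formula shows that $x^{j+4}\in(xVu)\,x^jV$. Hence $x^{4n}\in(xVu)^nV^n=0$, and the formula for $r[x^{4n}]$ gives $y^{4n+2}=0$. By the argument of Step 3, the new algebra vanishes in degree $(2n+1)^2$.

## 4. The lower bound for $\gamma_A$.

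From now on, $\frac14e^2<a\le e^2$. In particular, $q(z)>0$ for all real $z$.

**4.1.** Define $0<\theta\le\frac\pi3$ by $\cos\theta=e/(2\sqrt a\,)$. Then
$$b_n=a^{n/2}\,\frac{\sin(n+1)\theta}{\sin\theta}.\tag{8}$$
Hence $N$ is determined by $(N+1)\theta<\pi\le(N+2)\theta$. Equivalently, $\varphi_{N+1}e^2\le a<\varphi_Ne^2$, where $\varphi_1=\infty$. The recursion for $b_n$ gives
$$qG=1+zU_0,\qquad\text{where}\quad U_0(z)=-b_{N+1}z^N+ab_Nz^{N+1}.$$
The polynomial $U_0$ has non-negative coefficients, and $g=g(e,a)$ is characterized by $U_0(1/g)=1$.

**4.2. Proof of Theorem 2.** We have $1/q=\sum_nb_nz^n$. By (2),
$$h_n=b_n+\sum_{j\le n-2}w_jb_{n-2-j}\ \ge\ b_n\qquad\text{for }n\le N.$$
Thus $H\ge G$ coefficientwise. If $0<z<1/\gamma_A$, then (3) yields
$$q(z)G(z)\le q(z)H(z)<1+z.$$
So $U_0(z)<1$, that is, $z<1/g$. This proves $\gamma_A\ge g$.

Assume that $\gamma_A=g$, and let $z$ increase to $z_0=1/g$. We obtain
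$$q(z_0)H(z_0)\le1+z_0=q(z_0)G(z_0),$$
and therefore $H=G$. Conversely, if $H=G$, then $U=U_0$, and (3) gives $\gamma_A=g$. By 2.2, this is the stated criterion for equality.

Finally, put $\alpha=\pi-(N+1)\theta$, so that $0<\alpha\le\theta$. For $u\ge1$, formula (8) gives
$$U_0\Bigl(\frac1{u\sqrt a}\Bigr)=\frac{\sqrt a}{u^{N+1}}\cdot\frac{\sin\alpha+u\sin(\theta-\alpha)}{\sin\theta}\ \ge\ \frac{\sqrt a}{u^{N+1}} .$$
For $u=a^{1/(2N+2)}$, the right hand side equals 1. Hence $g\ge u\sqrt a$. $\square$

## 5. Generic algebras.

In this section, $k$ is infinite.

**5.1.** Let $h_n(e,a)$ be the minimum of $\dim B_n$ over all quadratic algebras $B$ of type $(e,a)$. It is a non-increasing function of $a$, and it is attained on a non-empty Zariski open set of $a$-tuples of relations.

By Theorem 1, $h_n(e,a)=0$ for large $n$. So finitely many open conditions yield an algebra $B$ with $\dim B_n=h_n(e,a)$ for all $n$. We call such a $B$, and the corresponding short local algebra $A$, *generic*. Since $q>0$, it follows from (3) that a generic $A$ minimizes $\gamma_A$. Thus the minimum $\gamma(e,a)$ exists.

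**5.2.** Iyudu and Shkarin [IS3, Lemma 1.2, Theorem 1.3] prove the following. For every $n\ge2$, there is a quadratic algebra $B$ with $e$ generators and at most $\varphi_ne^2+\frac12(1+\varphi_n)e+\frac14$ relations such that $B_n=0$. In particular,
$$h_n(e,a)=0\qquad\text{if }n\ge3\text{ and }a-e\ge\varphi_ne^2 .\tag{9}$$

We need a counterpart below the threshold $\varphi_ne^2$. The grouping of monomials into relations in the next proof is modelled on [IS3]. The count uses Anick's idea of non-overlapping leading monomials [A1], here with an ordering of the letters which depends on their position in the word.

**5.3. Proposition.** *If $n\ge2$ and $a+e\le\varphi_ne^2$, then $h_j(e,a)=b_j$ for all $j\le n$.*

Proof. We first find integers
$$e=d_1\ge d_2\ge\dots\ge d_n\ge0\qquad\text{with}\qquad d_i(e-d_{i+1})\ge a\quad(1\le i<n).$$
Let $b'_i=b_i(e,a+e)$. By (8), we have $b'_i>0$ for $i<n$ and $b'_n\ge0$. The quotients $\rho_i=b'_i/b'_{i-1}$ satisfy $\rho_1=e$ and $\rho_{i+1}=e-(a+e)/\rho_i$.

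Define $d_1=e$ and $d_{i+1}=e-\lceil a/d_i\rceil$. If $0<\rho_i\le d_i\le e$, then
$$d_{i+1}\ge e-(a+e)/d_i\ge\rho_{i+1}.$$
Hence $d_i\ge\rho_i$ for all $i\le n$. The sequence is non-increasing, since the recursion is monotone and $d_2\le d_1$. So it has the required properties.

*The relations.* Let $x_1,\dots,x_e$ be the generators. For $1\le i<n$, call a monomial $x_ux_v$ *active at $i$* if $u\le d_i$ and $v>d_{i+1}$. At least $a$ monomials are active at each $i$. If $x_ux_v$ is active at $i$ but not at $i+1$, then $u>d_{i+1}$, and the monomial is never active again.

For each $i$ we choose distinct monomials $\mu_{i,1},\dots,\mu_{i,a}$ which are active at $i$. For $i=1$ the choice is arbitrary. Afterwards, we put $\mu_{i+1,\nu}=\mu_{i,\nu}$ whenever this monomial is still active, and we fill the remaining places with other active monomials.

Let $f_\nu$ be the sum of the distinct monomials among $\mu_{1,\nu},\dots,\mu_{n-1,\nu}$. The elements $f_1,\dots,f_a$ have disjoint supports. So they define a quadratic algebra $B$ of type $(e,a)$.

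*Leading monomials.* In position $i$ of a word, order the letters so that
$$x_{d_i}\succ x_{d_i-1}\succ\dots\succ x_1\succ\text{ all other letters}.$$
Order the words of each length $j\le n$ lexicographically from the left.

Let $\mu_{i,\nu}=x_ux_v$. A monomial of $f_\nu$ which was dropped before step $i$ has first index greater than $d_i$. A monomial of $f_\nu$ which is chosen after $\mu_{i,\nu}$ has been dropped has first index smaller than $u$. Thus $\mu_{i,\nu}$ is the leading monomial of $f_\nu$ in positions $i,i+1$.

Call a word *reduced* if there are no $i,\nu$ such that it has $\mu_{i,\nu}$ in positions $i,i+1$. It follows that $B_j$ is spanned by the reduced words of length $j$.

*The count.* Let $c_j$ be the number of reduced words of length $j$, and let $1\le j<n$. The first letter of $\mu_{j,\nu}$ has index at most $d_j$, whereas the second letter of any $\mu_{j-1,\nu'}$ has index greater than $d_j$. Hence the non-reduced words of length $j+1$ whose first $j$ letters form a reduced word are exactly the words $f\mu_{j,\nu}$ with $f$ reduced of length $j-1$.

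This gives $c_{j+1}=ec_j-ac_{j-1}$. Therefore $\dim B_j\le c_j=b_j$ for $j\le n$. Since $n\le N$, the opposite inequality holds by 4.2. $\square$

**5.4. Proof of Theorem 3 (a).** The hypothesis gives $N\ge2$ and
$$\varphi_{N+1}e^2+e\le a\le\varphi_Ne^2-e.$$
By 5.3 and (9), the generic algebra has Hilbert series $G$. Theorem 2 yields $\gamma(e,a)=g(e,a)$.

Fix $m\ge2$. An excluded value of $a$ either satisfies $\frac14e^2<a<\varphi_me^2+e$, or it has distance less than $e$ from $\varphi_ne^2$ for some $n<m$. Since $\varphi_m-\frac14=\frac14\tan^2\frac\pi{m+1}$, there are $O(e^2/m^2+em)$ such values. Now take $m$ of order $e^{1/3}$. $\square$

**5.5. Proof of Theorem 3 (b).** Let $A$ be generic and $\varepsilon>0$, and put $m=\lceil(\log e)^2\rceil$. We show that $\gamma_A\le(1+\varepsilon)g$ for all large $e$, independently of $a$. Since $H$ is a polynomial, by (3) it suffices to prove that $U(z)<1$ for
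$$z=\frac1{(1+\varepsilon)g}\le\frac1{(1+\varepsilon)\sqrt a}.$$

*Case 1: $a+e\le\varphi_me^2$.* By 5.3 and (8), we have $h_j=b_j\le(j+1)a^{j/2}$ for $j\le m$. In particular, $w_j=0$ for $j\le m-2$. Since $h_{i+j}\le h_ih_j$, we get
$$h_j\le(m+1)^{1+j/m}a^{j/2}\qquad\text{for all }j.$$
Fix $\delta$ with $(1+\varepsilon)^{-1}<\delta<1$. For large $e$, the bound $w_j\le ah_j$ gives
$$U(z)\le\sqrt a\,(m+1)\sum_{j\ge m-1}\delta^j .$$
This tends to 0, since $\sqrt a\le e$ and $m\ge(\log e)^2$.

*Case 2: $a+e>\varphi_me^2$.* By part (a), we may assume that $|a-\varphi_ne^2|<e$ for some $n$. In the present case we can take $2\le n\le m$.

We have $\varphi_j-\varphi_{j+1}\ge(j+2)^{-3}$. So for large $e$, the consecutive numbers $\varphi_je^2$ with $j\le m+1$ differ by at least $2e+1$. Thus $N\in\{n-1,n\}$, and 5.3 and (9) give $h_j=b_j$ for $j<n$ and $h_{n+1}=0$. Hence
$$H=G+\eta z^n\quad\text{with}\quad0\le\eta\le h_n,\qquad\text{and}\qquad U=U_0+\eta z^{n-1}q .$$
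If $n=2$, then $h_2=e^2-a=b_2$, so $\eta=0$ and we are done.

Let $n\ge3$, and put $a'=\lfloor\varphi_ne^2\rfloor-e$. Then $\varphi_{n+1}e^2\le a'\le a$. By 5.1 and 5.3,
$$\eta\le h_n(e,a')=b_n(e,a').$$
The angle $\theta'$ attached to $(e,a')$ in 4.1 satisfies $\theta'\ge\frac\pi{n+2}$ and
$$0\le\tan^2\tfrac\pi{n+1}-\tan^2\theta'=4(\varphi_ne^2-a')/e^2\le8/e .$$
Therefore $\frac\pi{n+1}-\theta'=O(n/e)$, and (8) gives $\eta=O(n^3a^{n/2}/e)$.

Since $N\le n$ and $n\ge3$, Theorem 2 yields $z^{n-1}\le a^{-(n-1)/2-1/4}$. Also, $q(z)\le2$ and $U_0(z)\le(1+\varepsilon)^{-1}$. Altogether,
$$U(z)\le\frac1{1+\varepsilon}+O\bigl(m^3e^{-1/2}\bigr),$$
which is smaller than 1 for large $e$. $\square$
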